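\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{natbib}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\spr}{\mathrm{spr}}
\newcommand{\st}{\le_{\mathrm{st}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A \v{S}id\'ak Inequality for the Largest Singular Value\\ of Correlated Gaussian Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Simultaneous inference about a matrix parameter depends on the operator norm of a Gaussian error matrix. The law of this norm is classical for independent entries. For correlated entries, often all that is available is a bound on the variance of each bilinear contrast. This paper determines the worst case under such a bound. If $X$ is a centered Gaussian $m\times n$ matrix and $\Var(u^TXv)\le1$ for all unit vectors $u$ and $v$, then $\|X\|$ is stochastically dominated by the norm of a matrix with independent standard normal entries. The condition is also necessary, and the independent matrix is the unique extremizer. In particular, the bound $\E\|X\|\le\sqrt m+\sqrt n$ and its Tracy--Widom refinements hold under arbitrary correlation, whereas Gaussian comparison of increments loses a factor $\sqrt2$. The result extends to complex matrices, to a general row covariance, to the $k$ leading singular values, and to the eigenvalue spread of a Hermitian matrix. It yields an unimprovable tuning constant for the matrix Dantzig selector, and shows that largest-root confidence intervals remain conservative without a Kronecker covariance.
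\end{abstract}

\noindent{\bf Key Words:} {\it Dantzig selector; Gaussian comparison; Largest root; Operator norm; Simultaneous inference; Weak variance.}

\section{Introduction}

Many statistical procedures are calibrated by the maximum of a family of correlated Gaussian errors. For finitely many errors the correlations can be ignored. By the inequality of \cite{Sidak1967} and \cite{Khatri1967}, if each error has variance at most one, then the largest absolute error is stochastically no larger than it would be for independent standard normal errors. When the parameter is a matrix, the relevant errors are the bilinear contrasts $u^TXv$. These form a continuum, and their maximum is the operator norm $\|X\|$. This norm calibrates largest-root confidence intervals, tests of rank, and nuclear norm regularization.

We prove the matrix counterpart of \v{S}id\'ak's inequality: among all Gaussian matrices whose bilinear contrasts have variance at most one, the matrix with independent entries has the stochastically largest norm. The statement is exact in every dimension and at every probability level. Nothing is assumed about the correlations, and the covariance may be singular.

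An example shows how little the hypothesis says about the covariance. Let $K$ be an $n\times n$ antisymmetric matrix with independent $N(0,1)$ entries above the diagonal. Let $g\sim N(0,1)$ be independent of $K$, and put
\begin{equation}\label{example}
X=K+gI_n .
\end{equation}
For unit vectors $u,v$ we have $\Var(u^TKv)=1-(u^Tv)^2$. Hence every contrast $u^TXv$ has variance exactly one, as it would for independent entries. Yet the covariance matrix of the $n^2$ entries has the eigenvalues $0$, $2$ and $n$. Moreover $\|X\|^2=g^2+\|K\|^2$ and $iK$ is a Wigner matrix, so $\|X\|/\sqrt n\to2$ in probability. This is also the limit for independent entries. A sharp comparison therefore has no room to lose anything at leading order, even for covariances far from the identity.

\subsection{The setup}

Let $X$ be a real $m\times n$ matrix whose entries are centered and jointly Gaussian. Its \emph{weak variance} is
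\[
\sigma_*^2(X)=\max_{|u|=|v|=1}\Var(u^TXv).
\]
Let $G$ be an $m\times n$ matrix with independent $N(0,1)$ entries. We write $S\st T$ if $P(S>c)\le P(T>c)$ for every $c$. The problem is to find
\begin{equation}\label{problem}
\sup\{P(\|X\|>c):\ \sigma_*(X)\le1\},\qquad c>0,
\end{equation}
and in particular the best constant $C$ in
\begin{equation}\label{const}
\E\|X\|\le C\,\sigma_*(X)\,(\sqrt m+\sqrt n).
\end{equation}
We show that
\begin{equation}\label{main}
\|X\|\st\sigma_*(X)\,\|G\| .
\end{equation}
Thus the supremum in \eqref{problem} is $P(\|G\|>c)$, and the best constant in \eqref{const} is $C=1$. We have not seen \eqref{main} formulated as a conjecture. To our knowledge, neither \eqref{problem} nor the constant in \eqref{const} was previously determined.

\subsection{Existing works}

For independent entries, $\E\|G\|\le\sqrt m+\sqrt n$ \citep{Gordon1985,DS2001}, and $\|G\|$ has Tracy--Widom fluctuations \citep{Johnstone2001}. The theorem of \cite{Anderson1955} transfers these bounds to $X$ when the \emph{whole} covariance matrix is at most the identity. In \eqref{example} this costs a factor $\sqrt n$.

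Bounds of the form \eqref{const} with some constant are standard. \citet[Lemma 1.1]{CP2011} use a covering argument to obtain, with high probability, a bound with leading term $4\sqrt{\log12}\,\sigma_*\max(m,n)^{1/2}$. \cite{CG2017} give PAC-Bayesian bounds of the same order for robust estimators of a matrix mean. The best constant we can extract from existing tools for every covariance is $C=\sqrt2$. Indeed, $uv^T-u'v'^T=(u-u')v^T+u'(v-v')^T$ gives
\[
\Var(u^TXv-u'^TXv')\le2\sigma_*^2\,(|u-u'|^2+|v-v'|^2),
\]
and the Sudakov--Fernique inequality applies. The factor $2$ cannot be removed from this estimate. It is attained in \eqref{example} as $\epsilon\to0$, with $u=v=e_1$ and with $u',v'$ proportional to $e_1\pm\epsilon e_2$. Direct comparison of increments, in the tradition of \cite{Slepian1962}, therefore does not give \eqref{main}.

Sharp leading constants are known under further assumptions. For independent entries with unequal variances, \cite{BvH2016} and \cite{BrvH2024} compare the moments of $X$ with those of a smaller i.i.d.\ matrix. The latter paper obtains an extremum principle for moments, though not for tail probabilities. For correlated entries, \cite{BBvH2023} prove
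\[
\E\|X\|\le\|\E X^TX\|^{1/2}+\|\E XX^T\|^{1/2}+C'\,(\tau\sigma)^{1/2}\log^{3/4}(m+n).
\]
Here $\sigma$ is the larger of the first two terms, and $\tau^2$ is the largest eigenvalue of the covariance matrix of the entries. This gives \eqref{const} with $C=1+o(1)$ when $\tau$ is sufficiently small. In \eqref{example}, however, the last term dominates. These results can be much stronger than \eqref{main} for sparse or very inhomogeneous matrices, since they use more information than $\sigma_*$. None of them gives an exact distributional comparison.

Our proof builds on the classical argument for rectangles in \cite{Sidak1968} and \cite{Jogdeo1970}. There, one differentiates along a path of covariances and applies Anderson's theorem on each facet of the cube. We apply the same principle to the faces of the operator norm ball, which are also centrally symmetric. Two further facts make this work. The Jacobian of the singular value decomposition is even and log-concave along each face. In addition, the remaining quadratic term can be bounded using a single rank-one contrast.

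Section 2 constructs the interpolation. Section 3 gives the comparison theorems and shows that they are sharp. Section 4 contains statistical applications, and Section 5 lists what remains open. Proofs are in the Appendix.

\section{A monotone interpolation}

We first fix notation. Let $\F$ be $\R$ or $\mathbb C$, and let $\beta=1$ or $2$ accordingly. We regard $\F^{m\times n}$ as a real Euclidean space, with $\ip\xi\zeta=\mathrm{Re}\,\tr(\xi^*\zeta)$ and $|\xi|=\ip\xi\xi^{1/2}$. A centered Gaussian matrix is any centered Gaussian element of this real space. The standard one is denoted by $G$; for $\F=\mathbb C$, its real and imaginary parts have independent $N(0,1)$ entries. The singular values of $\xi$ are $s_1(\xi)\ge s_2(\xi)\ge\cdots$, and
\[
\|\xi\|_{(k)}=\{s_1(\xi)^2+\cdots+s_k(\xi)^2\}^{1/2},\qquad\text{so that }\|\xi\|_{(1)}=\|\xi\|.
\]
For a Hermitian matrix, $\spr(\xi)=\lambda_{\max}(\xi)-\lambda_{\min}(\xi)$.

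The construction works in any finite-dimensional Euclidean space $\mathcal E$ with a norm $N$. Let $X$ be a centered Gaussian element of $\mathcal E$ with covariance operator $\Sigma$. Let $X_\infty$ be the intended extremizer, a centered Gaussian element with positive definite covariance $\Delta$. For $t\ge0$, let $X_t$ be centered Gaussian with covariance
\begin{equation}\label{path}
\Sigma_t=\Delta+e^{-t\Delta^{-1}}(\Sigma-\Delta)\,e^{-t\Delta^{-1}}.
\end{equation}
This is the law at time $t$ of an Ornstein--Uhlenbeck process that starts at $X$ and has the law of $X_\infty$ as its equilibrium. Since $\Sigma_t\succeq\Delta(I-e^{-2t\Delta^{-1}})$, the operator $\Sigma_t$ is invertible for $t>0$.

Let $\pi=\nabla(N^2/2)$, which exists almost everywhere. For a smooth increasing function $\psi$, Lemma \ref{flow} gives
\begin{equation}\label{deriv}
\frac{d}{dt}\E\,\psi\{N(X_t)^2/2\}
=\E\Big[\psi'\{N(X_t)^2/2\}\,\big\langle\Sigma_t^{-1}X_t-\Delta^{-1}X_t,\ \pi(X_t)\big\rangle\Big].
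\end{equation}
The inner product on the right can have either sign. We shall show that its conditional mean given $\pi(X_t)$ is nonnegative. For the operator norm, $\pi(\xi)$ is the best rank-one approximation of $\xi$. Conditioning on it leaves free only a block of size $(m-1)\times(n-1)$, which ranges over a convex set symmetric about the origin.

\section{Theory}

We prove a comparison under general conditions and then specialize it to matrices. The second subsection shows that the hypotheses and conclusions are sharp.

\subsection{Upper bound analysis}

Let $\mathcal Z\subset\mathcal E$ be a set of contrasts. We use the following conditions.

\begin{itemize}
\item[(A1)] There are a measure $\rho$ on $\mathcal Z$ and, for $\rho$-almost every $x$, a subspace $W_x$ and a function $w_x\ge0$ on $W_x$, such that
\begin{equation}\label{fiber}
\int_{\mathcal E}\varphi(\xi)\,d\xi=\int_{\mathcal Z}\rho(dx)\int_{W_x}\varphi(x+y)\,w_x(y)\,dy
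\end{equation}
for every Borel function $\varphi\ge0$. Each $w_x$ is even, log-concave and bounded, with bounded support and positive integral. Whenever $w_x(y)>0$, we have $\pi(x+y)=x$ and $N(x+y)=|x|$.

\item[(A2)] The operators $\Delta^{-1}$ and $e^{-t\Delta^{-1}}$, $t>0$, map $\mathcal Z$ into itself. For $\rho$-almost every $x$, the vector $\Delta^{-1}x$ is orthogonal to $W_x$.

\item[(A3)] $\Var\ip Xz\le\ip{\Delta z}z$ for every $z\in\mathcal Z$.
\end{itemize}

Condition (A1) concerns only the norm. We allow $W_x=\{0\}$, in which case the inner integral is evaluation at $y=0$. Condition (A2) concerns the extremizer. The only assumption on $X$ is (A3), which involves variances of single contrasts and not covariances between them.

\begin{thm}\label{general}
Under (A1)--(A3), the probability $P\{N(X_t)>c\}$ is nondecreasing in $t\in[0,\infty]$ for every $c$. In particular, $N(X)\st N(X_\infty)$.
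\end{thm}

Taking $\mathcal Z$ to be the matrices of rank at most $k$ gives the main result.

\begin{thm}\label{singular}
Let $X$ be a centered Gaussian matrix in $\F^{m\times n}$, let $A$ be a positive definite $m\times m$ matrix, and let $1\le k\le\min(m,n)$. Suppose that
\begin{equation}\label{rankk}
\Var\ip Xz\le\tr(z^*Az)\quad\text{for every $z$ of rank at most $k$.}
\end{equation}
Then $\|X\|_{(k)}\st\|A^{1/2}G\|_{(k)}$.
\end{thm}

For $\F=\R$ and $k=1$, condition \eqref{rankk} says that $\mathrm{Cov}(Xv)\preceq A$ for every unit vector $v$. The choice $A=\sigma_*^2(X)I_m$ gives \eqref{main}. Every upper bound for the largest root of a Wishart matrix thus carries over to correlated matrices, with no loss.

\begin{cor}\label{bounds}
Let $X$ be a real centered Gaussian $m\times n$ matrix.
\begin{itemize}
\item[(i)] If $\mathrm{Cov}(Xv)\preceq A$ for every unit vector $v$, with $A$ positive definite, then
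\[
\E\|X\|\le(\tr A)^{1/2}+(n\|A\|)^{1/2},
\]
and for every $t\ge0$,
\[
P\big\{\|X\|>(\tr A)^{1/2}+\|A\|^{1/2}(\sqrt n+t)\big\}\le e^{-t^2/2}.
\]
\item[(ii)] There is a universal constant $c_0>0$ such that, if $\sigma_*(X)\le1$ and $n\le m$, then
\[
P\big(\|X\|>\sqrt m+\sqrt n+n^{-1/6}t\big)\le c_0^{-1}\exp(-c_0t^{3/2}),\qquad 0\le t\le n^{1/6}m^{1/2}.
\]
\end{itemize}
\end{cor}

Part (i) does not depend on the number of rows, except through $\tr A$. In part (ii) the deviations are on the Tracy--Widom scale $n^{-1/6}$, whereas Gaussian concentration gives only the scale one.

For Hermitian matrices, the quantity that obeys an exact comparison is the spread. When $m=n$, let $H=(G+G^*)/\sqrt2$. This is the Gaussian orthogonal or unitary ensemble, scaled so that $\Var\,\mathrm{Re}\,H_{12}=1$.

\begin{thm}\label{spread}
Let $X$ be a centered Gaussian Hermitian matrix in $\F^{n\times n}$, $n\ge2$. If
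\begin{equation}\label{offdiag}
\Var\,\mathrm{Re}(a^*Xb)\le1\quad\text{for all orthonormal }a,b,
\end{equation}
then $\spr(X)\st\spr(H)$.
\end{thm}

Under \eqref{offdiag}, the comparison of the means of the two spreads also follows from the Sudakov--Fernique inequality. The new content of Theorem \ref{spread} is the comparison of the whole distributions.

\subsection{Lower bound analysis}

The bounds above are attained by $A^{1/2}G$ and $H$. The next theorem shows that there are no other extremizers, and that in the isotropic case the variance conditions are necessary. It also shows why Theorem \ref{spread} is stated for the spread.

\begin{thm}\label{sharp}
\begin{itemize}
\item[(i)] In Theorem \ref{singular}, $\E\|X\|_{(k)}=\E\|A^{1/2}G\|_{(k)}$ only if $X$ has the law of $A^{1/2}G$. In Theorem \ref{spread}, $\E\,\spr(X)=\E\,\spr(H)$ only if the traceless parts of $X$ and $H$ have the same law.
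\item[(ii)] Let $X$ be a centered Gaussian matrix and $\sigma>0$. If $\|X\|_{(k)}\st\sigma\|G\|_{(k)}$, then \eqref{rankk} holds with $A=\sigma^2I_m$. If $X$ is Hermitian and $\spr(X)\st\spr(H)$, then \eqref{offdiag} holds.
\item[(iii)] There is a real symmetric centered Gaussian $2\times2$ matrix $X$ with $\Var(u^TXu)=\Var(u^THu)$ for all $u$, for which $\|X\|\st\|H\|$ is false.
\end{itemize}
\end{thm}

Theorems \ref{singular} and \ref{sharp} together give, for real matrices,
\[
\|X\|\st\sigma\|G\|\quad\Longleftrightarrow\quad\sigma\ge\sigma_*(X),
\]
and
\[
\max_{\sigma_*(X)\le1}P(\|X\|>c)=P(\|G\|>c)\quad\text{for all }m,n,c.
\]
This solves \eqref{problem}. Since $\E\|G\|/(\sqrt m+\sqrt n)\to1$ as $m=n\to\infty$, the constant $C=1$ in \eqref{const} cannot be lowered.

\section{Statistical applications}

In this section all matrices are real. Let $q_\alpha$ be the upper $\alpha$ quantile of $\|G\|$. By Corollary \ref{bounds}, $q_\alpha\le\sqrt m+\sqrt n+\{2\log(1/\alpha)\}^{1/2}$.

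\subsection{Tuning the matrix Dantzig selector}

Suppose that we observe $y=\mathcal A(M)+\varepsilon$, where $M$ is an unknown $m\times n$ matrix, $\mathcal A$ is a known linear map, and $\varepsilon\sim N(0,\sigma^2I)$. The matrix Dantzig selector of \cite{CP2011} minimizes the nuclear norm of $M'$ subject to
\[
\|\mathcal A^*\{y-\mathcal A(M')\}\|\le\lambda .
\]
The parameter $\lambda$ should be just large enough for the true matrix $M$ to be feasible. Assume that $|\mathcal A(uv^T)|\le\kappa$ for all unit vectors $u,v$. This is the matrix analogue of normalizing the columns of a design. Then
\[
\Var\{u^T\mathcal A^*(\varepsilon)v\}=\sigma^2|\mathcal A(uv^T)|^2\le\sigma^2\kappa^2 .
\]
By \eqref{main}, the choice
\begin{equation}\label{lambda}
\lambda=\sigma\kappa\,q_\alpha
\end{equation}
makes $M$ feasible with probability at least $1-\alpha$. No smaller value works for all such designs, as the design $\mathcal A=\kappa\,\mathrm{vec}$ shows.

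Under the restricted isometry property one may take $\kappa^2=1+\delta_1$, where $\delta_r$ is the isometry constant at rank $r$. If $M$ is feasible and has rank at most $r$, and if $\delta_{4r}<\sqrt2-1$, then the squared Frobenius error is at most $C_0r\lambda^2$, with $C_0$ depending only on $\delta_{4r}$ \citep[Theorem 2.4]{CP2011}. For large square matrices and fixed $\alpha$, replacing the value of $\lambda$ in their Lemma 1.1 by \eqref{lambda} reduces this bound by a factor of about $4\log12\approx9.9$.

\subsection{Simultaneous intervals for bilinear contrasts}

Let $\hat M$ be an unbiased Gaussian estimator of $M$. Let $\hat\sigma^2\sim\sigma^2\chi^2_\nu/\nu$ be independent of $\hat M$. Largest-root intervals, which go back to \cite{RB1953}, are exact when the covariance of $\hat M$ is a Kronecker product. Suppose only that, for known positive definite matrices $A$ and $B$,
\[
\Var(u^T\hat Mv)\le\sigma^2\,(u^TAu)(v^TBv)\quad\text{for all }u,v .
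\]
Let $r_\alpha$ be the upper $\alpha$ quantile of $\|G\|/(\chi^2_\nu/\nu)^{1/2}$, with independent numerator and denominator. The matrix $\sigma^{-1}A^{-1/2}(\hat M-M)B^{-1/2}$ has weak variance at most one. Conditioning on $\hat\sigma$ and applying \eqref{main} gives
\[
P\Big[\,|u^T(\hat M-M)v|\le r_\alpha\,\hat\sigma\,\{(u^TAu)(v^TBv)\}^{1/2}\ \text{ for all }u,v\Big]\ge1-\alpha .
\]
Thus a Kronecker working model that is conservative for each contrast separately is conservative for all of them simultaneously.

\subsection{The largest-root test under heteroscedasticity}

Let $(x_i,e_i)$, $i=1,\ldots,L$, be i.i.d.\ in $\R^m\times\R^n$, with $m$ and $n$ fixed. Suppose that $\E\,x_ie_i^T=0$ and that $\E\{(u^Tx_i)^2(v^Te_i)^2\}\le\kappa^2$ for all unit vectors $u,v$. We do not assume that $x_i$ and $e_i$ are independent. The matrix $L^{-1/2}\sum_ix_ie_i^T$ converges in law to a Gaussian matrix with weak variance at most $\kappa^2$. Hence
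\[
\limsup_{L\to\infty}P\Big(\Big\|L^{-1/2}\sum_{i=1}^Lx_ie_i^T\Big\|\ge\kappa q_\alpha\Big)\le\alpha .
\]
A single fourth-moment bound therefore suffices to calibrate the test from Wishart tables.

\section{Conclusion and discussion}

Given only the weak variance of a Gaussian matrix, independent entries are the worst case for its operator norm, exactly and in every dimension. The proof uses one geometric fact. After the leading singular component is fixed, the rest of the matrix has an even log-concave weight. The same fact gives the results for several singular values and for the spread.

Theorem \ref{singular} allows a general covariance on one side only. We do not know whether $\Var(u^TXv)\le(u^TAu)(v^TBv)$ implies $\|X\|\st\|A^{1/2}GB^{1/2}\|$ when neither $A$ nor $B$ is a multiple of the identity. Our argument does not apply, because the corresponding Ornstein--Uhlenbeck semigroup does not preserve rank. Section 4.2 avoids this difficulty by standardizing both sides.

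We have also not treated the largest eigenvalue of a Hermitian matrix on its own, for which the faces are not symmetric. For vectors, the one-sided problem is the weak simplex conjecture, recently resolved by \cite{Mulgund2026}. Finally, we give no method for computing $\sigma_*$. The applications need only an upper bound for it.

\appendix
\section*{Appendix A}

We start with four lemmas. The first is the Fokker--Planck equation for \eqref{path} in weak form.

\begin{lem}\label{flow}
Let $\psi$ be bounded and continuously differentiable on $[0,\infty)$, with bounded derivative. Then $t\mapsto\E\,\psi\{N(X_t)^2/2\}$ is continuous on $[0,\infty]$, and \eqref{deriv} holds for $0<t<\infty$.
\end{lem}

\begin{proof}
Put $F=\psi(N^2/2)$. Continuity in $t$ holds because $F$ is bounded and continuous, $\Sigma_t$ is continuous in $t$, and $\Sigma_t\to\Delta$ as $t\to\infty$.

For $t>0$, let $p_t$ be the density of $X_t$. It satisfies $\nabla p_t(\xi)=-\Sigma_t^{-1}\xi\,p_t(\xi)$ and $\partial_tp_t=\frac12\tr(\dot\Sigma_t\nabla^2p_t)$. From \eqref{path},
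\[
\dot\Sigma_t=2I-\Delta^{-1}\Sigma_t-\Sigma_t\Delta^{-1}.
\]
Since the Hessian is symmetric,
\[
\partial_tp_t=\mathrm{div}\{(I-\Delta^{-1}\Sigma_t)\nabla p_t\}
=-\mathrm{div}\{(\Sigma_t^{-1}\xi-\Delta^{-1}\xi)\,p_t\}.
\]
The function $F$ is bounded and locally Lipschitz. Its gradient $\psi'(N^2/2)\,\pi$ grows at most linearly. The density $p_t$ and its derivatives have Gaussian decay, locally uniformly in $t>0$. We may therefore differentiate $\int Fp_t$ under the integral sign and integrate by parts, which gives \eqref{deriv}.
\end{proof}

The next lemma is the main inequality. Its first step is Anderson's theorem in differential form. We derive it from the theorem of \cite{Prekopa1973} that marginals of log-concave functions are log-concave.

\begin{lem}\label{score}
Let $\Gamma$ be a positive definite operator on $\mathcal E$, and write $Q(\xi,\zeta)=\ip{\Gamma^{-1}\xi}\zeta$. Let $W$ be a subspace. Let $w\ge0$ be an even, log-concave, bounded function on $W$, with bounded support and positive integral. Fix $x\in\mathcal E$, and let $Y$ have density on $W$ proportional to
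\[
w(y)\exp\{-Q(x+y,x+y)/2\}.
\]
Then, for every $\eta$ orthogonal to $W$,
\begin{equation}\label{key}
\E\,Q(x+Y,x)\ge2\ip\eta x-\ip{\Gamma\eta}\eta .
\end{equation}
Equality implies $x=\Gamma\eta$.
\end{lem}

\begin{proof}
Write $x=x_0+y_0$, where $y_0\in W$ and $Q(x_0,y)=0$ for all $y\in W$. For $y\in W$,
\begin{align*}
Q(x+y,x+y)&=Q(x_0,x_0)+Q(y_0+y,y_0+y),\\
Q(x+y,x)&=Q(x_0,x_0)+Q(y_0+y,y_0).
\end{align*}
Define
\[
h(s)=\int_Ww(y)\exp\{-Q(y+sy_0,y+sy_0)/2\}\,dy,\qquad s\in\R.
\]
The two identities give
\begin{equation}\label{split}
\E\,Q(x+Y,x)=Q(x_0,x_0)-h'(1)/h(1).
\end{equation}

The function $h$ is positive. It is even because $w$ is even, and it is log-concave by Pr\'ekopa's theorem. Hence $h'(1)\le0$. Next,
\[
0\le Q(x_0-\Gamma\eta,\,x_0-\Gamma\eta)=Q(x_0,x_0)-2\ip\eta{x_0}+\ip{\Gamma\eta}\eta,
\]
and $\ip\eta{x_0}=\ip\eta x$ because $\eta\perp W$. Together with \eqref{split}, this proves \eqref{key}.

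Suppose that equality holds. Then $x_0=\Gamma\eta$ and $h'(1)=0$. The concave function $\log h$ has zero derivative at $0$ and at $1$, so it is constant on $[0,1]$. Since $w$ has bounded support, $h$ is real analytic, and so $h$ is constant on $\R$. If $y_0\ne0$, then $h(s)\to0$ as $s\to\infty$, which is a contradiction. Hence $y_0=0$ and $x=\Gamma\eta$.
\end{proof}

To verify (A1) we use two classical integration formulas \citep[Section 4.1]{AGZ2010}. Let $U$ and $V$ be independent Haar distributed orthogonal ($\beta=1$) or unitary ($\beta=2$) matrices of orders $m$ and $n$. Put $q=\min(m,n)$ and $\delta=|m-n|$. Let $D(s)$ be the $m\times n$ diagonal matrix with diagonal $s$. For Borel $\varphi\ge0$,
\begin{equation}\label{svd}
\int_{\F^{m\times n}}\varphi\,d\xi
=c\int_{s_1>\cdots>s_q>0}\E\,\varphi\{UD(s)V^*\}\prod_is_i^{\beta(\delta+1)-1}\prod_{i<j}(s_i^2-s_j^2)^\beta\,ds.
\end{equation}
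On the Hermitian $n\times n$ matrices,
\begin{equation}\label{weyl}
\int\varphi\,d\xi
=c'\int_{\lambda_1>\cdots>\lambda_n}\E\,\varphi\{V\diag(\lambda)V^*\}\prod_{i<j}(\lambda_i-\lambda_j)^\beta\,d\lambda.
\end{equation}
The constants do not depend on $\varphi$. These formulas are usually stated for invariant $\varphi$, and the general case follows by averaging over the group. The weight in \eqref{weyl} is unchanged by a common shift of the $\lambda_i$. Hence \eqref{weyl} also holds, with another constant, when both integrals are restricted to trace zero.

\begin{lem}\label{svdfiber}
Let $\mathcal E=\F^{m\times n}$ and $N=\|\cdot\|_{(k)}$, and let $\mathcal Z$ be the set of matrices of rank at most $k$. Then (A1) holds with $W_x=\{y:\ x^*y=0,\ yx^*=0\}$.
\end{lem}

\begin{proof}
If $k=q$, then $N=|\cdot|$ and $\pi$ is the identity. We take $\rho$ to be Lebesgue measure, and $W_x=\{0\}$ for almost every $x$. Assume from now on that $k<q$.

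Let $U'$ and $V'$ be further independent Haar matrices, of orders $m-k$ and $n-k$. In \eqref{svd} we may replace $U$ by $U\diag(I_k,U')$ and $V$ by $V\diag(I_k,V')$. The argument of $\varphi$ then becomes $x+y$, where
\[
x=UD(s_1,\ldots,s_k,0,\ldots,0)V^*,\qquad
y=U\begin{pmatrix}0&0\\0&U'D(s_{k+1},\ldots,s_q)V'^*\end{pmatrix}V^*.
\]
The weight in \eqref{svd}, including the ordering constraint, is a product of three factors. The first depends only on $s_1,\ldots,s_k$. The second is the weight in \eqref{svd} for $(m-k)\times(n-k)$ matrices, evaluated at $s_{k+1},\ldots,s_q$; note that $\delta$ is the same for these dimensions. The third is
\[
w_x(y)=1\{\|y\|<s_k\}\prod_{i=1}^k\prod_{j=1}^{q-k}\{s_i^2-s_j(y)^2\}^\beta .
\]
Now apply \eqref{svd} in the reverse direction to the lower block. The integral over $s_{k+1},\ldots,s_q$, $U'$ and $V'$ becomes a constant multiple of $\int_{W_x}\varphi(x+y)w_x(y)\,dy$. This depends on $(s_1,\ldots,s_k,U,V)$ only through $x$. Thus \eqref{fiber} holds, with $\rho$ the image of the remaining weighted measure.

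The function $w_x$ is even and bounded, has bounded support, and is positive near $0$. To see that it is log-concave, identify $y$ with its lower block and put
\[
\mathcal H(y)=\begin{pmatrix}0&y\\y^*&0\end{pmatrix}.
\]
The eigenvalues of $\mathcal H(y)$ are $\pm s_j(y)$, $j\le q-k$, together with $\delta$ zeros. Hence
\[
\det\{s_iI+\mathcal H(y)\}=s_i^\delta\prod_{j=1}^{q-k}\{s_i^2-s_j(y)^2\}.
\]
On the convex set $\{\|y\|<s_k\}$, the matrices $s_iI+\mathcal H(y)$, $i\le k$, are positive definite and depend affinely on $y$. Since $\log\det$ is concave on positive definite matrices, $w_x$ is log-concave.

Finally, $N(\xi)^2/2$ is the maximum of $|\xi\Pi|^2/2$ over orthogonal projections $\Pi$ of rank $k$. At $\xi=x+y$ with $w_x(y)>0$, the maximizer is unique and is the projection onto the row space of $x$. So $N^2/2$ is differentiable at $\xi$, with $\pi(\xi)=\xi\Pi=x$ and $N(\xi)=|x|$.
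\end{proof}

\begin{lem}\label{spreadfiber}
Let $\mathcal E$ be the space of traceless Hermitian matrices in $\F^{n\times n}$. Let $N=\spr/\sqrt2$, and let
\[
\mathcal Z=\{r(uu^*-vv^*):\ r>0,\ u,v\text{ orthonormal}\}.
\]
Then (A1) holds, and $W_x$ is orthogonal to $x$.
\end{lem}

\begin{proof}
If $n=2$, then $N=|\cdot|$ and $\mathcal Z=\mathcal E\setminus\{0\}$, and we take $W_x=\{0\}$. Let $n\ge3$. On the hyperplane $\sum_i\lambda_i=0$, use the linear coordinates
\[
r=\frac{\lambda_1-\lambda_n}2,\qquad \mu_i=\lambda_i-\frac{\lambda_1+\lambda_n}2,\quad 2\le i\le n-1 .
\]
The ordering constraint becomes $r>\mu_2>\cdots>\mu_{n-1}>-r$. The weight in \eqref{weyl} becomes
\[
(2r)^\beta\prod_{i}(r^2-\mu_i^2)^\beta\prod_{i<j}(\mu_i-\mu_j)^\beta .
\]
Let $u$ and $v$ be the first and last columns of $V$. Then
\[
V\diag(\lambda)V^*=x+y,\qquad x=r(uu^*-vv^*),\qquad y=T-\frac{\tr T}{n}I_n,
\]
where $T$ is Hermitian, $Tu=Tv=0$, and the eigenvalues of $T$ on $\{u,v\}^\perp$ are the $\mu_i$. The linear map $T\mapsto y$ is injective. Let $W_x$ be its image on the Hermitian matrices with $Tu=Tv=0$. Since $\tr x=0$ and $xT=0$, we have $x\perp W_x$.

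As in Lemma \ref{svdfiber}, we rotate the middle $n-2$ columns of $V$ by an independent Haar matrix and apply \eqref{weyl} in the reverse direction to $T$. This gives \eqref{fiber} with
\[
w_x(y)=1\{\|T\|<r\}\,\{\det(rI-T)\det(rI+T)\}^\beta,
\]
where the determinants are taken on $\{u,v\}^\perp$. This function is even, log-concave and bounded, has bounded support, and is positive near $0$.

When $w_x(y)>0$, the largest and smallest eigenvalues of $x+y$ are simple. Their eigenvectors are $u$ and $v$, and their difference is $2r$. Hence $N(x+y)=\sqrt2\,r=|x|$ and $\nabla N(x+y)=(uu^*-vv^*)/\sqrt2$. It follows that $\pi(x+y)=x$.
\end{proof}

\noindent{\bf Proof of Theorem \ref{general}.}
Fix $0<t<\infty$. For $z\in\mathcal Z$, the vector $z_t=e^{-t\Delta^{-1}}z$ lies in $\mathcal Z$ by (A2). So \eqref{path} and (A3) give
\begin{equation}\label{preserved}
\ip{(\Sigma_t-\Delta)z}z=\ip{(\Sigma-\Delta)z_t}{z_t}\le0 .
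\end{equation}

Let $\psi$ be as in Lemma \ref{flow} and nondecreasing. The integrand in \eqref{deriv} is absolutely integrable, so \eqref{fiber} applies to it and gives
\begin{equation}\label{integral}
\frac d{dt}\E\,\psi\{N(X_t)^2/2\}=\int_{\mathcal Z}\psi'(|x|^2/2)\,Z_t(x)\,J_t(x)\,\rho(dx).
\end{equation}
Here
\[
Z_t(x)=\int_{W_x}p_t(x+y)w_x(y)\,dy>0,\qquad
J_t(x)=\E\ip{\Sigma_t^{-1}(x+Y)}x-\E\ip{\Delta^{-1}(x+Y)}x,
\]
and $Y$ has density $p_t(x+y)w_x(y)/Z_t(x)$ on $W_x$.

Put $\eta=\Delta^{-1}x$. By (A2), $\eta\perp W_x$, so the second expectation in $J_t(x)$ equals $\ip\eta x=\ip{\Delta\eta}\eta$. Lemma \ref{score} with $\Gamma=\Sigma_t$ bounds the first expectation, and we obtain
\begin{equation}\label{J}
J_t(x)\ge2\ip\eta x-\ip{\Sigma_t\eta}\eta-\ip\eta x=\ip{(\Delta-\Sigma_t)\eta}\eta\ge0 .
\end{equation}
The last inequality is \eqref{preserved}, which applies because $\eta\in\mathcal Z$.

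Thus $\E\,\psi\{N(X_t)^2/2\}$ is nondecreasing on $(0,\infty)$, and by continuity on $[0,\infty]$. For $c\ge0$, the indicator of $(c^2/2,\infty)$ is an increasing limit of such functions $\psi$. The theorem follows by monotone convergence.\qed

\medskip
\noindent{\bf Proof of Theorem \ref{singular}.}
Use the setting of Lemma \ref{svdfiber}, with $\Delta\xi=A\xi$. This is the covariance operator of $A^{1/2}G$. The operators $\Delta^{-1}$ and $e^{-t\Delta^{-1}}$ are left multiplications, so they do not increase rank. For $y\in W_x$ we have $yx^*=0$, and therefore
\[
\ip{\Delta^{-1}x}y=\mathrm{Re}\,\tr(x^*A^{-1}y)=\mathrm{Re}\,\tr(A^{-1}yx^*)=0 .
\]
So (A2) holds. Condition (A3) is \eqref{rankk}, and Theorem \ref{general} applies.\qed

\medskip
\noindent{\bf Proof of Corollary \ref{bounds}.}
By Theorem \ref{singular}, it suffices to prove (i) for $X=A^{1/2}G$ and (ii) for $X=G$. The inequality of \cite{Chevet1978}, in the form of \cite{Gordon1985}, gives
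\[
\E\|A^{1/2}G\|\le(\tr A)^{1/2}+(n\|A\|)^{1/2}.
\]
The map $G\mapsto\|A^{1/2}G\|$ is $\|A\|^{1/2}$-Lipschitz, so the tail bound in (i) follows from Gaussian concentration. For $X=G$, part (ii) is the Wishart case of \citet[Theorem 1.4]{BrvH2024}.\qed

\medskip
\noindent{\bf Proof of Theorem \ref{spread}.}
Subtracting a multiple of the identity changes neither the spread nor \eqref{offdiag}. We may therefore replace $X$ and $H$ by their traceless parts and use the setting of Lemma \ref{spreadfiber}. For Hermitian $z$ we have $\ip Hz=\sqrt2\ip Gz$. So the traceless part of $H$ has covariance $\Delta=2I$ on $\mathcal E$, and (A2) holds.

Let $z=r(uu^*-vv^*)\in\mathcal Z$. The vectors $a=(u+v)/\sqrt2$ and $b=(u-v)/\sqrt2$ are orthonormal, and $z=r(ab^*+ba^*)$. Hence
\begin{equation}\label{equiv}
\Var\ip Xz=4r^2\,\Var\,\mathrm{Re}(a^*Xb),\qquad \ip{\Delta z}z=4r^2 .
\end{equation}
Every orthonormal pair $a,b$ arises in this way. So (A3) is equivalent to \eqref{offdiag}, and Theorem \ref{general} applies.\qed

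\medskip
\noindent{\bf Proof of Theorem \ref{sharp}.}
(i) We treat both cases in the general setting. If $N(X)\st N(X_\infty)$ and the means agree, then the two laws agree. Take $\psi(r)=1-e^{-r}$. The nondecreasing function $t\mapsto\E\,\psi\{N(X_t)^2/2\}$ then has equal values at $0$ and $\infty$, so it is constant.

Since $\psi'>0$, \eqref{integral} and \eqref{J} show that $J_1(x)=0$ for $\rho$-almost every $x$. For such $x$, equality holds in Lemma \ref{score}, so $x=\Sigma_1\Delta^{-1}x$. Put $R=\Sigma_1\Delta^{-1}-I$. By (A1), $R\pi(\xi)=0$ for almost every $\xi$.

For any $a\in\mathcal E$, the locally Lipschitz function $N^2$ thus has zero derivative almost everywhere in the direction $R^*a$. It is therefore invariant under translation by $R^*a$, which gives $N(R^*a)=N(0)=0$. Hence $R=0$, that is, $\Sigma_1=\Delta$. By \eqref{path}, $\Sigma=\Delta$.

(ii) In both cases $\Delta=\gamma^2I$ for a scalar $\gamma>0$, and
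\[
|\ip\xi z|/|z|\le N(\xi)\le|\xi|\qquad\text{for all }\xi\in\mathcal E\text{ and nonzero }z\in\mathcal Z .
\]
If $N(X)\st N(X_\infty)$, then as $c\to\infty$,
\[
P\{|\ip Xz|>c|z|\}\le P(|X_\infty|>c)=\exp\{-(1+o(1))\,c^2/(2\gamma^2)\}.
\]
Since $\ip Xz$ is Gaussian, this forces $\Var\ip Xz\le\gamma^2|z|^2$. This is \eqref{rankk} in the first case. By \eqref{equiv}, it is \eqref{offdiag} in the second.

(iii) Let $g_1,g_2,g_3$ be independent $N(0,1)$ variables. For $a,b>0$, put
\[
X_{a,b}=a\begin{pmatrix}g_1&g_2\\g_2&-g_1\end{pmatrix}+b\,g_3I_2 .
\]
Then $\Var(u^TX_{a,b}u)=a^2+b^2$ for every unit vector $u$, and $X_{1,1}$ has the law of $H$. The density of $X_{a,b}$ at the origin is proportional to $1/(a^2b)$. Take $a^2=4/3$ and $b^2=2/3$, so that $a^2+b^2=2$ and $a^2b=(32/27)^{1/2}$. As $c\to0$,
\[
\frac{P(\|X_{a,b}\|\le c)}{P(\|H\|\le c)}\to\Big(\frac{27}{32}\Big)^{1/2}<1 .
\]
Hence $\|X_{a,b}\|\st\|H\|$ fails.\qed

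\end{document}
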